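# The non-abelian Brumer–Stark conjecture and the noncommutative main conjecture for totally real fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the minus part of the equivariant Tamagawa number conjecture at $s=0$, over $\mathbf Z$, for every Galois CM extension of a totally real field. This gives the non-abelian Brumer–Stark annihilation theorem. We also prove the main conjecture of noncommutative Iwasawa theory for totally real fields, at every prime $p$ and with no hypothesis on $\mu$-invariants.

## 1. Introduction

Throughout, $K$ is a totally real number field. Let $L/K$ be a finite Galois extension with $L$ a CM field, let $G=\mathrm{Gal}(L/K)$, and let $c\in G$ be complex conjugation. Dasgupta and Kakde [DK] proved the Brumer–Stark conjecture away from 2 when $G$ is abelian. We treat arbitrary $G$.

**Theorem A.** *For every such $L/K$ and every $k\ge1$, the equivariant Tamagawa number conjecture (ETNC) of [BF] holds for $h^0(\operatorname{Spec}L)(1-k)$ with coefficients in $\mathbf Z[G]/(c-(-1)^k)$. In particular, the minus part of the ETNC at $s=0$ holds over $\mathbf Z$.*

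**Theorem B.** *Let $p$ be any prime. Let $F/K$ be a totally real Galois extension that is finite over the cyclotomic $\mathbf Z_p$-extension of $K$. Then the equivariant Iwasawa main conjecture holds for $F/K$.*

The precise statement is in §2.3. For odd $p$ it is the statement that Ritter–Weiss [RW1] and Kakde [Ka] proved assuming $\mu=0$. Theorem 7.1 extends it to $p$-adic Lie extensions of any dimension.

For the third theorem, let $S$ be a finite set of places of $K$ containing the archimedean and ramified places. Let $T$ be a disjoint finite set such that no root of unity $\neq1$ in $L$ is congruent to $1$ at all primes above $T$. Put
$$\theta_{S,T}=\sum_{\chi\in\mathrm{Irr}(G)}L_{S,T}(\check\chi,0)\,e_\chi .$$
Let $\mathrm{Sel}^T_S(L)$ be the Selmer module of [BKS] and [DK, §3.1], and let $\#$ be the involution $g\mapsto g^{-1}$. A square matrix $Y$ over $\mathbf Q[G]$ has a generalized adjoint $Y^*$ with $YY^*=Y^*Y=\mathrm{nr}(Y)$, the reduced norm. The *denominator ideal* $\mathcal D(G)$ consists of the central $x\in\mathbf Z[G]$ such that $xY^*$ is integral whenever $Y$ is. For abelian $G$ it equals $\mathbf Z[G]$.

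**Theorem C.** *For every prime $p$, the $\mathbf Z_p[G]$-module $\mathrm{Sel}_S^T(L)\otimes\mathbf Z_p$ is presented by a square matrix of reduced norm $\theta_{S,T}^\#$. Consequently*
$$\mathcal D(G)\,\theta_{S,T}\subset\mathrm{Ann}_{\mathbf Z[G]}\,\mathrm{Cl}^T(L).$$

Non-abelian statements of this kind were conjectured by Nickel [Ni1] and Burns [Bu2]. By [JN1, §3], Theorem C also gives Nickel's formulations of the Brumer and Brumer–Stark conjectures at every odd prime.

### Previous results

* **Abelian groups.** The minus ETNC at $s=0$ was deduced from [DK] away from 2 by Bullach–Burns–Daoud–Seo [BBDS]. Dasgupta–Kakde–Silliman [DKS] proved it over $\mathbf Z$, using [DKSW]. The abelian main conjecture is due to Johnston–Nickel [JN2] for odd $p$ and to Kurihara for $p=2$ (see [DKS, §1.2]).
* **Non-abelian groups, unconditionally.** For odd $p$, Theorem B and the $p$-part of Theorem A were known when the Sylow $p$-subgroups are abelian ([JN2], [Ni2], [DKS, §1.2]), and for certain special families. Nickel [Ni2] proved the version over a maximal order for odd $p$.
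* **Non-abelian groups in general.** Theorem B required $p$ odd and $\mu=0$. Burns's proof [Bu3] of the $p$-part of Theorem A at $s=0$ required, in addition, Gross's order of vanishing conjecture.

We remove all of these hypotheses. We do not prove $\mu=0$, Gross's conjecture, or the uniqueness clause (vanishing of $SK_1$) that is sometimes added to the main conjecture. The abelian minus ETNC is an input to our proof, so at $p=2$ we depend on [DKSW] and [DKS].

### Method

On each abelian subquotient, the abelian theory gives $\zeta=u\xi$, where $\zeta$ is the $p$-adic $L$-function, $\xi$ is the algebraic characteristic element, and $u$ is a unit. We must show that these units come from a single unit of the noncommutative Iwasawa algebra. This amounts to congruences between them.

Both $\zeta$ and $\xi$ satisfy the Möbius–Wall congruences of Ritter–Weiss. By induction this gives $(u-1)\xi\equiv0$ modulo a trace ideal. If $\mu>0$, one cannot cancel $\xi$.

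The new step (§4 and §6) is to adjoin an auxiliary cyclic extension of degree $p^r$, with generator $1+t$. We choose it so that $\xi$ modulo $p$ vanishes at $t=0$ to an order *independent of $r$*. For large $r$ we can then cancel $\xi$, and afterwards set $t=0$.

Auxiliary extensions were introduced in this subject by Wiles [Wi], and are used in [BBDS] and [DKS] to cancel Euler factors. Our primes are chosen in the manner of Kolyvagin and Taylor–Wiles. The congruences of §3 and the induction on central subgroups are ideas of Ritter–Weiss [RW1, RW2]; we give short proofs valid for all $p$. Lemma 5.1 adapts the logarithmic methods of Oliver and Taylor [Ol]. The recent preprint [H] also concerns horizontal Iwasawa theory. I have not been able to consult it, and it may overlap with §4.

## 2. The main conjecture and the abelian input

Fix a prime $p$. Let $K_\infty/K$ be the cyclotomic $\mathbf Z_p$-extension, $\Gamma$ its Galois group, and $\kappa$ the $p$-adic cyclotomic character. Until the proof of Theorem C, $S$ is a finite set of places containing the archimedean and $p$-adic places. Let $G_S$ be the Galois group of the maximal extension of $K$ unramified outside $S$, and let $G_S^+$ be that of its maximal totally real subextension.

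### 2.1 Norms

For a profinite group $\mathcal G$ put $\Lambda(\mathcal G)=\mathbf Z_p[[\mathcal G]]$. Modules are left modules and matrices act on row vectors. For $U\le\mathcal G$ open and $X\in M_m(\Lambda(\mathcal G))$, let $N_U(X)\in\Lambda(U^{ab})$ be the determinant of $X$ on $\Lambda(U^{ab})\otimes_{\Lambda(U)}\Lambda(\mathcal G)^m$. It is invariant under the normalizer of $U$. For a continuous character $\lambda$ of $U$,
$$\lambda(N_UX)=\det\,(\mathrm{Ind}_U^{\mathcal G}\lambda)(X).\tag{1}$$

### 2.2 The complex

Let $M$ be a pro-$p$ $G_S$-module on which all complex conjugations act as $-1$. For real $v$, the normalized cochain complex $C^\bullet(K_v,M)$ is the direct sum of $[M\xrightarrow{-2}M]$, in degrees $0,1$, and $C^{\ge2}(K_v,M)$. Put
$$C_S(M)=\mathrm{Cone}\Big(C^\bullet(G_S,M)\to\bigoplus_{v\in S,\ v\nmid\infty}C^\bullet(K_v,M)\oplus\bigoplus_{v\mid\infty}C^{\ge2}(K_v,M)\Big)[-1].$$
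There is an exact triangle
$$R\Gamma_c(\mathcal O_{K,S},M)\to C_S(M)\to\bigoplus_{v\mid\infty}[M\xrightarrow{-2}M].\tag{2}$$
Thus $C_S(M)$ is compactly supported cohomology when $p$ is odd. It is acyclic outside degrees $1,2,3$. With $M^*=\mathrm{Hom}_{cts}(M,\mu_{p^\infty})$, Poitou–Tate duality gives
$$H^2(C_S(M))^\vee=H^1(G_S^+,M^*),\qquad H^3(C_S(M))^\vee=H^0(G_S^+,M^*).\tag{3}$$
Indeed, by (2), $H^2(C_S(M))$ is the cokernel of $\bigoplus_{v\mid\infty}H^1(K_v,M)\to H^2_c$. It is therefore dual to the classes in $H^1(G_S,M^*)$ that are trivial at the real places.

Let $F\supset K_\infty$ be a totally real $p$-adic Lie extension of $K$, unramified outside $S$, with group $\mathcal G$. Put $\Lambda=\Lambda(\mathcal G)$. Let $\mathbb T$ be $\Lambda$ with $\sigma\in G_S$ acting by $x\mapsto\kappa(\sigma)x\sigma^{-1}$, and put $C=C_S(\mathbb T)$.

By [FK, 1.6.5 and 2.1.3] and (2), the complex $C$ is perfect, has class $0$ in $K_0(\Lambda)$, and commutes with base change. By (3), $H^3(C)=\mathbf Z_p$, and $H^2(C)$ is the Galois group over $F$ of the maximal totally real abelian pro-$p$ extension unramified outside $S$.

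**Lemma 2.1.** *Let $g\in\mathcal G$ have nontrivial image in $\Gamma$. There is a square matrix $X$ over $\Lambda$ and an exact triangle*
$$[\Lambda\xrightarrow{1-g}\Lambda]\to C\to[\Lambda^m\xrightarrow{X}\Lambda^m],$$
*with the first complex in degrees $2,3$ and the last in degrees $1,2$.*

*Proof.* The base change of $C$ to any simple module is acyclic outside degrees $1,2,3$. So $C$ is represented by finitely generated projectives $P^1\to P^2\to P^3$. Lift a generator of $H^3(C)$ to $a\in P^3$. Then $(1-g)a$ is a coboundary, which defines the first map. Its cone has $H^3=0$, so is represented by two projectives in degrees $1,2$. They have the same class in $K_0(\Lambda)$, so we may take both free of the same rank. ∎

We call $(g,X)$ a *presentation*.

### 2.3 The main conjecture

A representation $\rho$ of $\mathcal G$ over $\overline{\mathbf Q}_p$ is *critical of weight $k\ge1$* if $\rho=\chi\kappa^k$ for an Artin representation $\chi$ of $G_S$. Put
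$$\mathcal L(\rho)=2^{-[K:\mathbf Q]\dim\chi}\,L_S(\chi,1-k).$$
This is algebraic by Siegel–Klingen. It is multiplicative in direct sums, invariant under induction, and nonzero if $k\ge2$.

Now assume $[F:K_\infty]<\infty$. Then $\mathcal G$ has arbitrarily small central open subgroups $\Gamma_0\cong\mathbf Z_p$. Let $\mathcal Q(\mathcal G)=\mathrm{Frac}(\Lambda(\Gamma_0))\otimes_{\Lambda(\Gamma_0)}\Lambda$ be the total ring of fractions. Let $\mathcal O$ be the localization of $\Lambda(\Gamma_0)$ at the prime $(p)$. For open $U\supset\Gamma_0$ put
$$\Lambda_\bullet(U^{ab})=\mathcal O\otimes_{\Lambda(\Gamma_0)}\Lambda(U^{ab})\subset\mathcal Q(U^{ab}).$$
This ring does not depend on $\Gamma_0$.

Let $K_U$ be the fixed field of $U$. By [DR] there is a unique $\zeta_U\in\mathcal Q(U^{ab})$ such that $(1-h)\zeta_U\in\Lambda(U^{ab})[1/2]$ for all $h\in U$, and $\rho(\zeta_U)=\mathcal L(\rho)$ for all critical characters $\rho$ of $U$. It is invertible, because its values in weight $k\geq 2$ are nonzero.

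Consider the localization sequence
$$K_1(\Lambda)\to K_1(\mathcal Q(\mathcal G))\xrightarrow{\partial}K_0(\Lambda,\mathcal Q(\mathcal G)),$$
where $\partial[X]$ is the class of $[\Lambda^m\xrightarrow X\Lambda^m]$ in degrees $1,2$. A *characteristic element* is a $\xi\in K_1(\mathcal Q(\mathcal G))$ with $\partial\xi=[C]$. Write $\xi_U=N_U(\xi)$. Theorem B is the following assertion.

> **(MC)** There is a characteristic element $\xi$ with $\xi_U=\zeta_U$ for every open $U\le\mathcal G$.

By Brauer induction, this says that the reduced norm of $\xi$ is given by the $p$-adic Artin $L$-functions.

Any two characteristic elements differ by a unit of the semilocal ring $\Lambda$. For one of them put
$$u_U=\zeta_U/\xi_U .$$
Then (MC) says that *some $x\in\Lambda^\times$ satisfies $N_U(x)=u_U$ for all $U$.*

Characteristic elements and the $\zeta_U$ are compatible with quotients of $\mathcal G$ by finite normal subgroups (base change), and with restriction to open subgroups (Shapiro's lemma). Adding a place $v$ to $S$ multiplies $\xi$ by $1-(\mathrm Nv)^{-1}\mathrm{Frob}_v$ and $\zeta_U$ by the norm of this element, so it leaves $u_U$ unchanged. Hence (MC) is independent of $S$, and it suffices to prove it after enlarging $F$.

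Call $F/K$ *admissible* if $[F:K_\infty]<\infty$ and $F\supset\mathbf Q(\mu_{p^\infty})^+$.

### 2.4 What the abelian theory gives

Let $T\Omega^-(L/K)$ be the image in $K_0(\mathbf Z[G]/(1+c),\mathbf R)$ of the Burns–Flach invariant of $h^0(\operatorname{Spec}L)$. Theorem A for $k=1$ says that it vanishes. It is rational by Stark's conjecture for odd characters [Ta, Ch. III], so it is determined by its $p$-components $T\Omega_p^-$.

Suppose $L\supset\mu_{2p}$ and put $\mathfrak A=\mathbf Z_p[G]/(1+c)$. Then $\mathfrak A$ is a direct factor of a group ring, and
$$T\Omega_p^-\in K_0(\mathfrak A,\mathbf Q_p)=Z(\mathfrak A[1/p])^\times/\mathrm{nr}(\mathfrak A^\times).$$
We view a representative $u$ as a multiplicative function on odd characters. We use three known facts. For the first two see [BF, §4] and [Bu1].

* **(T1)** The invariant is functorial. Composing $u$ with inflation gives the invariant of a Galois CM subextension. Composing $u$ with induction gives the invariant of $L/K'$, for totally real $K'\supset K$.
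* **(T2)** Let $S$ contain the ramified places. Up to conventions of sign and involution, $T\Omega_p^-$ is the quotient of the leading terms $(L_S^*(\chi,0))_\chi$ by the refined Euler characteristic of $R\Gamma_c(\mathcal O_{K,S},\mathfrak A)$, trivialized by the regulator. Here $\sigma$ acts on $\mathfrak A$ by $x\mapsto x\sigma^{-1}$. The $\chi$-part of this complex is rationally acyclic exactly when $L_S(\chi,0)\ne0$, and its trivialization is then the canonical one.
* **(T3)** $T\Omega^-_p=0$ if $G$ is abelian ([BBDS] for odd $p$; [DKS, Theorem 1] for all $p$).

**Proposition 2.2.** *Let $F/K$ be admissible, with presentation $(g,X)$.*

*(a) $X$ is invertible over $\mathcal Q(\mathcal G)$, and $\xi=[X][1-g]^{-1}$ is a characteristic element. Each $u_U$ lies in $\Lambda(U^{ab})^\times$.*

*(b) There is a Galois-equivariant homomorphism $f$ from the virtual Artin characters of $\mathcal G$ to $\overline{\mathbf Q}_p^\times$ with $f(\mathrm{Ind}_U^{\mathcal G}\lambda)=\lambda(u_U)$ for all linear $\lambda$ of finite order.*

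*(c) Suppose $x\in\Lambda^\times$ satisfies $N_U(x)=u_U$ for all $U$. Then $T\Omega^-_p(L/K)=0$ for every Galois CM extension $L\subset F(\mu_{2p})$. Moreover, for every critical $\rho$,*
$$\det\rho(x)\,\det\rho(X)=\det(1-\rho(g))\,\mathcal L(\rho).$$

*Proof.* Write $F(\mu_{2p})$ as an increasing union of Galois CM extensions $L_j\supset K(\mu_{2p})$, with rings $\mathfrak A_j$. The map $\sigma\mapsto\kappa(\tilde\sigma)\tilde\sigma$, where $\tilde\sigma$ is either lift of $\sigma$, identifies $\Lambda$ with $\varprojlim\mathfrak A_j$. It carries $\mathbb T$ to the Galois modules in (T2).

By (T2), (2) and Lemma 2.1, $T\Omega^-_p(L_j/K)$ has a representative $u$ such that
$$\det(1-\rho(g))\,\mathcal L(\rho)=u(\chi)\det\rho(X)\qquad(\rho=\chi\kappa,\ \chi\text{ odd}).\tag{4}$$
Both sides vanish when $L_S(\chi,0)=0$. The representatives satisfying (4) form a nonempty compact set, and by (T1) these sets form an inverse system. So we may choose one function $u$ that works for all $j$.

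(a) Apply (T1) and (T3) to the maximal abelian subextension of $L_j/K_U$, and let $j\to\infty$. We obtain $u'_U\in\Lambda(U^{ab})^\times$ with
$$(\lambda\kappa)(u'_U)=u(\mathrm{Ind}\,\lambda)\tag{5}$$
for all critical characters $\lambda\kappa$ of $U$ of weight one. These characters separate the elements of $\Lambda(U^{ab})$. So (1) and (4) give $N_U(1-g)\,\zeta_U=u'_U\,N_U(X)$. Taking $U=\Gamma_0$ shows that $X$ is invertible over $\mathcal Q(\mathcal G)$. Then $\xi$ is a characteristic element and $u_U=u'_U$.

(b) Let $k$ run through positive multiples of $2(p-1)$ tending $p$-adically to $0$. Define
$$f(\chi)=\lim_k\frac{\det(1-\chi\kappa^k(g))\,\mathcal L(\chi\kappa^k)}{\det\chi\kappa^k(X)}.$$
For $\chi=\mathrm{Ind}\,\lambda$ the quotient is $(\lambda\kappa^k)(u_U)$, which tends to $\lambda(u_U)$. By Brauer induction, $f$ is defined for all $\chi$ and has the stated properties.

(c) A character on which $c$ acts by a given sign is a $\mathbf Z$-combination of characters induced from linear characters, of the same sign, of subgroups containing $c$. So (5) gives $u(\chi)=\det\chi\kappa(x)$ for all odd $\chi$. Hence $T\Omega_p^-(L_j/K)=0$, and (T1) gives the first assertion. The formula follows from (4) in weight one. In weight $k\ge2$ it follows by Brauer induction, since all values are nonzero. ∎

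For any given $g$, every characteristic element has the form $[X][1-g]^{-1}$, because we may multiply a row of $X$ by a unit.

## 3. The Möbius–Wall congruences

Let $A$ be an open normal subgroup of a profinite group $B$, and put $\Sigma=B/A$. This group acts on $A^{ab}$. Put $\mathrm{tr}_\Sigma=\sum_{\sigma\in\Sigma}\sigma$. Define the Möbius function on subgroups of $\Sigma$ by $\mu(1)=1$ and $\sum_{V\le W}\mu(V)=0$ for $W\ne1$.

For $A\le U\le B$, the transfer induces a ring homomorphism $\mathrm{ver}_U:\Lambda(U^{ab})\to\Lambda(A^{ab})$. In the setting of §2.3 it extends to $\Lambda_\bullet$, since it sends $\gamma\in\Gamma_0\subset A$ to $\gamma^{[U:A]}$. For a family $(y_U)$ put
$$\mathrm{MW}(y_U)=\sum_{A\le U\le B}\mu(U/A)\,\mathrm{ver}_U(y_U).$$

### 3.1 The algebraic congruence

Let $R$ be a commutative ring with a $\Sigma$-action. Let $\mathcal B(R)\subset\prod_{V\le\Sigma}R$ be the set of families
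$$\Big(\sum_{y\in Y^V}w(y)\Big)_V,$$
where $Y$ is a finite $\Sigma$-set and $w:Y\to R$ is equivariant. Disjoint unions and products show that $\mathcal B(R)$ is an $R^\Sigma$-subalgebra. Decomposing $Y$ into orbits shows that it is an image of $\bigoplus_WR^W$, so it is compact if $R$ is. It is functorial for additive equivariant maps of $R$. For $(r_V)\in\mathcal B(R)$,
$$\sum_V\mu(V)\,r_V=\sum_{y\text{ with trivial stabilizer}}w(y)\ \in\ \mathrm{tr}_\Sigma R.\tag{6}$$

**Proposition 3.1.** *For every square matrix $X$ over $\Lambda(B)$, the family $(\mathrm{ver}_UN_UX)_{U/A}$ lies in $\mathcal B(\Lambda(A^{ab}))$.*

*Proof.* By continuity we may assume that $X$ has entries in the abstract group ring $\mathbf Z[B]$. Introduce a variable $T$, with $\mathrm{ver}_U(T)=T^{[U:A]}$. It suffices to show that the family attached to $1-T(1-X)$ lies in $\mathcal B(\Lambda(A^{ab})[T]/T^j)$ for every $j$. Indeed, its entries are polynomials, so we can take $j$ above their degrees and sum the coefficients.

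Modulo $T^j$, elementary operations make this matrix diagonal, with entries congruent to $1$ modulo $T$. Each entry is a finite product of elements $(1-hT^i)^{\pm1}$ with $h\in B$ and $i\ge1$. A subring is closed under inverting unipotent elements. So it suffices to treat $(1-hT^i)^{-1}$.

Let $n$ be the order of $h$ in $\Sigma$. On the $\Sigma$-set $\mathcal P=A\backslash B/\langle h\rangle$ define the equivariant weight $w(Ax\langle h\rangle)=xh^nx^{-1}T^{in}$. We have
$$N_U(1-hT^i)=\prod_{x\in U\backslash B/\langle h\rangle}\big(1-xh^{l_x}x^{-1}T^{il_x}\big),$$
where $l_x$ is the length of the $h$-orbit of $Ux$. By the double coset formula for the transfer, $\mathrm{ver}_U(xh^{l_x}x^{-1}T^{il_x})$ is the product of the weights over the $V$-orbit of $Ax\langle h\rangle$, where $V=U/A$. Hence
$$\mathrm{ver}_UN_U(1-hT^i)^{-1}=\prod_{o\in V\backslash\mathcal P}\Big(1-\prod_{\pi\in o}w(\pi)\Big)^{-1}=\sum_{\substack{a:\mathcal P\to\mathbf Z_{\ge0}\\ V\text{-invariant}}}\ \prod_{\pi}w(\pi)^{a(\pi)}.$$
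Modulo $T^j$ this is a family of the required form. ∎

**Corollary 3.2.** *(a) Suppose $\Sigma$ is a $p$-group and $z\in A$ is central in $B$ of order $p$. If $N_U(X)\equiv1\pmod{1-z}$ for all $A\le U\le B$, then $N_A(X)-1\in\mathrm{tr}_\Sigma\Lambda(A^{ab})$.*

*(b) Let $F/K$ be admissible, let $B\le\mathcal G$ be open, and let $\xi$ be a characteristic element. Then $\mathrm{MW}(\xi_U)\in\mathrm{tr}_\Sigma\Lambda_\bullet(A^{ab})$.*

*Proof.* (a) We may assume $\Sigma\ne1$. For $U\ne A$ we have $\mathrm{ver}_U(z)=z^{[U:A]}=1$. Thus $\mathrm{MW}(N_UX)=N_A(X)-1$, and (6) applies.

(b) Write $\xi=[X][1-g]^{-1}$ with $g\in\Gamma_0\subset A$, and restrict both matrices to $\Lambda(B)$. Their families lie in $\mathcal B(\Lambda_\bullet(A^{ab}))$. The family of $1-g$ is a unit of $\prod_V\Lambda_\bullet(A^{ab})$. That ring is finite over $\mathcal O$, hence integral over $\mathcal B(\Lambda_\bullet(A^{ab}))$, so the inverse lies in this subring too. Now apply (6). ∎

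### 3.2 The analytic congruence

We use two standard results.

**(E) Eisenstein series** ([DR, (6.1)], restricted to the diagonal). Let $K'$ be totally real, let $k\ge4$ be even, and let $\chi$ be a totally even ray class character modulo $\mathfrak f\ne(1)$. Then
$$2^{-[K':\mathbf Q]}L_{\mathfrak f}(\chi,1-k)+\sum_{(\alpha,\mathfrak b)}\chi(\mathfrak b)\,\mathrm N\mathfrak b^{k-1}\,q^{\mathrm{Tr}\,\alpha}$$
is an elliptic modular form of weight $k[K':\mathbf Q]$, level $\mathrm N\mathfrak f\cdot\mathrm{disc}(K')$, and character $d\mapsto\chi(d\mathcal O_{K'})$. The sum is over integral ideals $\mathfrak b$ prime to $\mathfrak f$ and totally positive $\alpha\in\mathfrak b$.

**(Q) The $q$-expansion principle** ([Kz]; [DR, (0.3)] over $\mathbf Q$). Suppose $\mathcal E\in M_w(\Gamma_1(N))$ has rational $q$-expansion, with all nonconstant coefficients in $b\mathbf Z_{(p)}$. Then $a_0(\mathcal E)-d^wa_0(\langle d\rangle\mathcal E)\in b\mathbf Z_{(p)}$ for every positive integer $d$ prime to $Np$.

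**Proposition 3.3.** *If $F/K$ is admissible and $B\le\mathcal G$ is open, then $\mathrm{MW}(\zeta_U)\in\mathrm{tr}_\Sigma\Lambda_\bullet(A^{ab})$.*

*Proof.* Fix an integer $d>1$ prime to $S$, to $|\Sigma|$ and to $\mathrm{disc}(K_A)$. Let $h_U\in U^{ab}$ be the Artin symbol of $d\mathcal O_{K_U}$. Transfer corresponds to extension of ideals, so $\mathrm{ver}_U(h_U)=h_A$. Also $1-h_A$ is a $\Sigma$-invariant unit of $\Lambda_\bullet(A^{ab})$. It therefore suffices to show that the invariant bounded measure
$$\vartheta=\mathrm{MW}\big((1-h_U)\zeta_U\big)$$
lies in $\mathrm{tr}_\Sigma\Lambda(A^{ab})$.

Let $y$ be an element of a finite $\Sigma$-equivariant quotient of $A^{ab}$, with stabilizer $\Sigma_y$ and characteristic function $\phi$. By compactness it suffices to show that $\int\phi\,d\vartheta\in|\Sigma_y|\mathbf Z_p$. By continuity we may replace $\phi$ by $\phi\kappa^k$, where $k$ is a positive multiple of $4(p-1)$.

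Let $\mathcal E_U$ be the series (E) for $K_U$, with weight parameter $k[U:A]$ and a modulus supported exactly on the finite places above $S$. Here we replace $\chi$, by linearity, with $\phi\circ\mathrm{ver}_U$, and $q$ with $q^{[U:A]}$. All the $\mathcal E_U$ have weight $w=k[K_A:\mathbf Q]$ and level prime to $d$. For $\mathcal E=\sum_U\mu(U/A)\mathcal E_U$, the interpolation property gives
$$\int\phi\kappa^k\,d\vartheta=a_0(\mathcal E)-d^wa_0(\langle d\rangle\mathcal E).$$

The pairs $(\alpha,\mathfrak b)$ for $K_U$ correspond to the pairs for $K_A$ fixed by $U/A$, because $\mathfrak b$ is prime to the ramified places. If a pair for $K_A$ has stabilizer $W$, then $\mathrm N\mathfrak b=n^{|W|}$ for an integer $n$ prime to $p$. The pair contributes
$$\phi(\mathfrak b)\,\mathrm N\mathfrak b^k\sum_{V\le W}\mu(V)\,n^{-[W:V]}$$
to the coefficient of $q^{\mathrm{Tr}\,\alpha}$ in $\mathcal E$.

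For a positive integer $a$, the sum $\sum_V\mu(V)a^{[W:V]}$ counts the maps $W\to\{1,\dots,a\}$ with trivial stabilizer. So it is divisible by $|W|$, and by continuity the same holds for $a=n^{-1}\in\mathbf Z_p$. The contribution is constant on the $\Sigma_y$-orbit of the pair, which has $[\Sigma_y:\Sigma_y\cap W]$ elements. Hence every nonconstant coefficient of $\mathcal E$ lies in $|\Sigma_y|\mathbf Z_{(p)}$, and (Q) finishes the proof. ∎

## 4. A horizontal substitute for $\mu=0$

Let $\mathbb F$ be a finite field of characteristic $p$, and let $\beta:G_S^+\to\mathbb F^\times$ be a character. Put
$$R=\mathbb F[[\Gamma]]=\mathbb F[[s]],\qquad E=\mathbb F((s)).$$
Let $\nu:G_S^+\to R^\times$ be the product of $\beta$ and the tautological character of $\Gamma$. Put
$$e=\dim_EH^1(G_S^+,E(\nu)).$$
This is finite. Iwasawa's conjecture predicts $e=0$, but we do not assume this.

Enlarging $S$ does not change this cohomology group. Indeed, for $w\notin S$, Frobenius acts on $\mathrm{Hom}(I_w,E(\nu))$ by $\nu(\mathrm{Frob}_w)/\mathrm Nw\ne1$, so every class is unramified at $w$.

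For a cyclic group $\Delta=\langle\delta\rangle$ of order $p^r$ put $t=\delta-1$, so that $E[\Delta]=E[t]/(t^{p^r})$.

**Proposition 4.1.** *For every $r\ge1$ there are a finite set $S'\supset S$ and a surjection $\psi:G_{S'}^+\to\Delta$, totally ramified at some place outside $S$, such that*
$$\dim_EH^1\big(G_{S'}^+,\ (E[t]/t^2)(\nu\psi)\big)=e.$$

*Proof.* **Step 1: characters ramified at one new prime.** Let $V_S\subset K^\times/K^{\times p^r}$ be the finite group of classes that are locally trivial at the finite places of $S$ and have valuation divisible by $p^r$ at all other finite places. It shrinks as $S$ grows. Enlarge $S$ so that $V_S$ is minimal and the $S$-class group is trivial. By minimality, the elements of $V_S$ are locally trivial at every finite place.

Let $w\notin S$ satisfy $\mathrm Nw\equiv1\pmod{p^r}$, and choose a surjection $\varphi:\mathcal O_w^\times\to\Delta$. It kills the kernel of
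$$\mathcal O_{K,S}^\times\to\prod_{v\in S,\ v\nmid\infty}K_v^\times/K_v^{\times p^r}.$$
Since $\mathbf Z/p^r$ is self-injective, this product has a $\Delta$-valued character whose pullback to $\mathcal O_{K,S}^\times$ is $\varphi^{-1}$. Together with $\varphi$, it defines an idele class character that is trivial at infinity. We obtain $\psi_w:G^+_{S\cup\{w\}}\to\Delta$, totally ramified at $w$.

If $e=0$, any such $\psi_w$ will do. Assume $e>0$.

**Step 2: two families of cocycles.** Choose cocycles $x_1,\dots,x_e:G_S^+\to R(\nu)$ giving a basis of $H^1(G_S^+,E(\nu))$.

Let $M=R(\nu^{-1})(1)$. By (3), $H^2(C_S(M))$ has $R$-rank $e$ and $H^3(C_S(M))$ is finite. The Euler characteristic is zero, so $H^1(C_S(M))$ also has rank $e$. Since $H^0(K_v,M)=0$ for finite $v$, this group consists of the classes in $H^1(G_S,M)$ that are trivial at all finite $v\in S$. Choose cocycles $y_1,\dots,y_e$ representing independent such classes.

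**Step 3: choice of primes.** Let $H\le G_S$ be the common kernel of $\beta$ and $\kappa$. The abelian group $G_S/H$ acts nontrivially on $E(\nu)$ and on $M\otimes_RE$, so it has no cohomology with these coefficients. Hence the homomorphisms $(x_j)_j$ and $(y_j)_j$ from $H$ to $E^e$ both have images that span $E^e$.

A group is not the union of two proper subgroups. So we can choose $h_1,\dots,h_e\in H$ successively, so that $\det(x_j(h_i))$ and $\det(y_j(h_i))$ are both nonzero. Let $b$ bound their $s$-adic valuations.

By Chebotarev's theorem there are distinct primes $w_1,\dots,w_e\notin S$ with Frobenius elements $\sigma_i$ so close to $h_i$ that:

* $\det(x_j(\sigma_i))$ and $\det(y_j(\sigma_i))$ have valuation at most $b$;
* $\nu(\sigma_i)\equiv1\pmod{s^{2b+1}}$;
* $\mathrm Nw_i\equiv1\pmod{p^r}$.

Put $S'=S\cup\{w_1,\dots,w_e\}$ and $\psi=\prod_i\psi_{w_i}$. Write $\psi\equiv1+\bar\psi t\pmod{t^2}$, with $\bar\psi:G_{S'}^+\to\mathbf F_p$. Lift $\sigma_i$ to the decomposition group at $w_i$. Let $\tau_i$ generate the maximal pro-$p$ quotient of its inertia group. Then $\bar\psi(\tau_i)\ne0$.

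**Step 4: no nonzero class lifts.** Consider the exact sequence
$$0\to E(\nu)\to(E[t]/t^2)(\nu\psi)\to E(\nu)\to0 .$$
It suffices to show that no nonzero class in $H^1(G_{S'}^+,E(\nu))$ lifts to the middle term.

Suppose one does. After scaling, it is represented by $x=\sum a_jx_j$ with $a_j\in R$ not all divisible by $s$. It lifts to a cocycle $x+tx'$, where $x':G_{S'}^+\to E$ is continuous and
$$x'(\sigma\tau)=x'(\sigma)+\nu(\sigma)x'(\tau)+\nu(\sigma)\bar\psi(\sigma)x(\tau).\tag{7}$$
On inertia at $w_i$, $x$ vanishes and $x'$ is a homomorphism to a group of exponent $p$. Since $\mathrm Nw_i\equiv1\pmod p$, it follows that $x'(\sigma_i\tau_i)=x'(\tau_i\sigma_i)$. By (7) this says
$$(\nu(\sigma_i)-1)\,x'(\tau_i)=\bar\psi(\tau_i)\,x(\sigma_i).\tag{8}$$

The last term of (7) lies in $R$. So $\bar x'=x'\bmod R$ is a cocycle with values in $(s^{-n}R/R)(\nu)$ for some $n$. This finite module is the Tate dual of $M/s^n$, under multiplication followed by $\mathrm{Tr}_{\mathbb F/\mathbf F_p}\mathrm{Res}_{s=0}$.

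For $a\in R$, the local invariants of $\bar x'\cup ay_j$ sum to zero. They vanish at the real places, where $\bar x'$ is trivial. They vanish at the finite places of $S$, where $y_j$ is trivial. They also vanish outside $S'$. At $w_i$ the class $y_j$ is unramified, so the tame local pairing gives the invariant
$$c_i\,\mathrm{Tr}\,\mathrm{Res}\big(a\,x'(\tau_i)\,y_j(\sigma_i)\big),$$
where $c_i\in\mathbf F_p^\times$ is independent of $a$ and $j$. Since $a$ is arbitrary,
$$\sum_ic_i\,x'(\tau_i)\,y_j(\sigma_i)\in R\qquad(1\le j\le e).$$

By Cramer's rule, $s^bx'(\tau_i)\in R$ for all $i$. By (8), $x(\sigma_i)\in s^{b+1}R$ for all $i$. By Cramer's rule again, every $a_j$ is divisible by $s$. This is a contradiction. ∎

Now let $F/K$ be admissible and let $\beta$ be a character of $\mathcal G$. Let $\tilde F$ be the compositum of $F$ and the field cut out by $\psi$. It is admissible. Its group is $\mathcal G\times\Delta$, because $\psi$ is totally ramified at a place that is unramified in $F$.

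**Corollary 4.2.** *For every presentation $(g,\tilde X)$ of $(\tilde F/K,S')$, we have $\det(\nu\psi)(\tilde X)\in t^eE[\Delta]^\times$.*

*Proof.* Let $J$ be the cokernel of $(\nu\psi)(\tilde X)$ over $E[\Delta]$. The element $1-(\nu\psi)(g)$ is a unit of $E[\Delta]$. So Lemma 2.1, base change and (3) give
$$\dim_EJ/t^iJ=\dim_EH^1\big(G^+_{S'},(E[t]/t^i)(\nu\psi)\big)=e\qquad(i=1,2).$$
Thus $tJ=t^2J$, so $tJ=0$ and $J\cong(E[\Delta]/t)^e$. The Smith normal form gives the claim. ∎

## 5. Group determinants

In this section $G$ is any finite group, and $R(G)$ is its ring of virtual $\overline{\mathbf Q}_p$-characters. Let $\mathcal H(G)$ be the group of Galois-equivariant homomorphisms $f:R(G)\to\overline{\mathbf Q}_p^\times$ with the following property. For each $U\le G$ there is $f_U\in\mathbf Z_p[U^{ab}]^\times$ such that $f(\mathrm{Ind}\,\lambda)=\lambda(f_U)$ for all linear characters $\lambda$ of $U$.

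By (1), $\mathcal H(G)$ contains the functions $\mathrm{Det}(x):\chi\mapsto\det\chi(x)$ for $x\in\mathbf Z_p[G]^\times$. We call these *determinants*.

A finite or profinite group is *$p$-elementary* if it is $Z\times P$, with $Z$ finite cyclic of order prime to $p$ and $P$ a pro-$p$ group.

**Lemma 5.1.** *Let $G=Z\times P$ be $p$-elementary, and let $z=a^{-1}b^{-1}ab$, with $a,b\in P$, be central of order $p$. Let $f\in\mathcal H(G)$ be trivial on the characters of $G/\langle z\rangle$. Suppose that*
$$f_A-1\in\mathrm{tr}_{B/A}\,\mathbf Z_p[A^{ab}]\qquad\text{whenever }Z\langle z\rangle\le A\trianglelefteq B\le G.\tag{9}$$
*Then $f$ is a determinant.*

*Proof.* The ring $\mathbf Z_p[Z]$ is a product of unramified extensions $O$ of $\mathbf Z_p$. We work in each factor $O[P]$. For $z\in U\le P$ we have $f_U\in1+(1-z)O[U^{ab}]$. Every irreducible character of $P$ is induced from a linear character of such a $U$, so the values of $f$ are principal units. Write
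$$\log f(\chi)=\sum_{[g]}c_g\,\chi(g),\qquad c_g\in O[1/p],$$
where the sum is over the conjugacy classes of $P$.

Since $(1-z)^p\in p(1-z)\mathbf Z_p[z]$ and $v_p(j!)\le(j-1)/(p-1)$, we have
$$(1-z)^j/j!\in(1-z)\mathbf Z_p[z]\qquad(j\ge1).\tag{10}$$

Fix $g\in P$, and let $A=\langle g,z\rangle$ and $n=[C_P(g):A]$. The centralizer acts trivially on $A$, so (9) gives
$$f_A-1\in nO[A]\cap(1-z)O[A]=n(1-z)O[A].$$
By (10), $\log f_A\in nO[A]$. By the formula for induced characters, the coefficient of $g$ in $\log f_A$ is $nc_g$. Hence $c_g\in O$.

The function $\log f$ vanishes on the characters of $P/\langle z\rangle$. So the $c_g$ sum to zero over each $\langle z\rangle$-orbit of conjugacy classes. Therefore $\log f(\chi)=\chi((1-z)y)$ for some $y\in O[P]$. Since $za$ is conjugate to $a$, we may subtract a multiple of $a$ from $y$ and assume that $y$ has augmentation zero.

Then $y$ is topologically nilpotent. By (10), $x=\exp((1-z)y)$ converges in $1+(1-z)O[P]$, and $\log\mathrm{Det}(x)=\log f$. By Corollary 3.2(a), $\mathrm{Det}(x)$ satisfies (9). Dividing by it, we may assume that the values of $f$ are $p$-power roots of unity.

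Let $z\in U\le P$. By Fourier inversion, the coefficients of $f_U$ lie in $O\cap\mathbf Z[1/p][\mu_{p^\infty}]=\mathbf Z$. By Parseval's identity their squares sum to $1$. As $f_U\equiv1\pmod{1-z}$, we get $f_U=z^i$ in $U^{ab}$ for some $i$.

If $U=P$, this element is $1$, because $z$ is a commutator. Otherwise $U$ is normal of index $p$ in a larger subgroup. Then (9) shows that the coefficient of the identity in $z^i-1$ is divisible by $p$, so again $f_U=1$. Hence $f=1$. ∎

The next reduction is standard. We include a proof to cover $p=2$.

**Lemma 5.2.** *Let $f\in\mathcal H(G)$. If $f\circ\mathrm{Ind}_H^G$ is a determinant for every $p$-elementary $H\le G$, then $f$ is a determinant.*

*Proof.* By Brauer induction the values of $f$ are units. Let $\bar f:R(G)\to\overline{\mathbf F}_p^\times$ be its reduction. The decomposition map to modular characters is surjective. Its kernel is generated by the elements $\mathrm{Ind}(\lambda-\lambda')$ with $\lambda,\lambda'$ congruent linear characters [De, §1]. Since the $f_U$ are integral, $\bar f$ kills this kernel.

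The ring $\mathbf F_p[G]/\mathrm{rad}$ is a product of matrix rings over finite fields. So $\bar f$ is the determinant of one of its units. Lifting this unit to $\mathbf Z_p[G]$ and dividing, we may assume that the values of $f$ are principal units.

Let $m$ be the prime-to-$p$ part of $|G|$, and let $O=\mathbf Z_p[\mu_m]$. The Witt–Berman theorem [Se, §12.6] gives
$$m\cdot1_G=\sum_H\mathrm{Ind}_H^G\alpha_H,$$
where each $H$ is $p$-elementary and $\alpha_H$ is a virtual character of $O[H]$-lattices. Write $f\circ\mathrm{Ind}_H^G=\mathrm{Det}(x_H)$. Then
$$f(\chi)^m=\prod_H\mathrm{Det}(x_H)(\alpha_H\cdot\chi|_H).$$

If $\alpha$ is the character of $\varrho:H\to GL_n(O)$, then $h\mapsto\varrho(h)h$ extends to a ring map $\mathbf Z_p[H]\to M_n(O[G])$. The image of $x_H$ has determinant $\chi\mapsto\mathrm{Det}(x_H)(\alpha\cdot\chi|_H)$. Since $O[G]$ is semilocal, $f^m\in\mathrm{Det}(O[G]^\times)$.

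This group is compact, and $f$ is a limit of powers of $f^m$. So $f\in\mathrm{Det}(O[G]^\times)$. Taylor's fixed point theorem [Fr, Theorem 10A] says that the Galois-equivariant elements of this group lie in $\mathrm{Det}(\mathbf Z_p[G]^\times)$. ∎

## 6. Proof of Theorem B

Let $F/K$ be admissible. The function $f$ of Proposition 2.2(b) lies in $\mathcal H(\mathcal G/\Gamma_0)$ for every $\Gamma_0$. It suffices to show that it is a determinant on each of these finite quotients. Compactness of $\Lambda^\times$ then gives a unit $x$ with $\mathrm{Det}(x)=f$ on all Artin characters, and hence $N_U(x)=u_U$ for all $U$.

The preimage in $\mathcal G$ of a $p$-elementary subgroup of $\mathcal G/\Gamma_0$ is $p$-elementary, since $\Gamma_0$ is central. By Lemma 5.2 we may therefore assume that $\mathcal G=Z\times P$ is $p$-elementary.

We use induction on the order of the finite group $[\mathcal G,\mathcal G]$, *over all admissible $p$-elementary extensions at once*. If $\mathcal G$ is abelian, take $x=u_{\mathcal G}$.

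Otherwise choose $a\in P$ whose image in the finite $p$-group $P/Z(P)$ is central of order $p$. Choose $b\in P$ not commuting with $a$. Then $z=a^{-1}b^{-1}ab$ is central of order $p$.

Call a characteristic element *normalized* if $u_U\equiv1\pmod{1-z}$ for every open $U\ni z$. Normalized elements exist, because (MC) holds for $\mathcal G/\langle z\rangle$ by induction, and units of $\Lambda(\mathcal G/\langle z\rangle)$ lift to $\Lambda$. The same is true for every admissible extension with group $\mathcal G\times\Delta$, where $\Delta$ is a cyclic $p$-group, since the commutator subgroup is unchanged.

By Lemma 5.1, the following proposition completes the induction.

**Proposition 6.1.** *Let $\xi$ be normalized, let $Z\langle z\rangle\le A\trianglelefteq B\le\mathcal G$ be open, and put $\Sigma=B/A$. Then $u_A-1\in\mathrm{tr}_\Sigma\Lambda(A^{ab})$.*

*Proof.* The group $\Sigma$ is a $p$-group, and we may assume it is nontrivial. Take $\Gamma_0\subset A$.

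**Step 1: reductions.** Two normalized elements differ by a unit $x$ with $N_U(x)\equiv1\pmod{1-z}$ for all $U\ni z$. By Corollary 3.2(a), the assertion does not depend on which normalized element we use.

The group $\Sigma$ preserves the map $A^{ab}\to\Gamma$, which is injective on $\Gamma_0$. So $A^{ab}\cong\Gamma_0\times Y$ as a $\Gamma_0\times\Sigma$-set, for some finite $\Sigma$-set $Y$. Hence $\Lambda(A^{ab})/\mathrm{tr}_\Sigma\Lambda(A^{ab})$ is a sum of modules $\Lambda(\Gamma_0)$ and $\Lambda(\Gamma_0)/p^j$. It therefore injects into its localization at $(p)$.

So it suffices to prove, for each primitive idempotent $\epsilon$ of $\mathbf Z_p[Z]$, that
$$\epsilon(u_A-1)\in\mathrm{tr}_\Sigma\Lambda_\bullet(A^{ab}).\tag{11}$$
This statement too is independent of the normalized element.

**Step 2: an Artinian ring.** Choose $\beta:Z\to\mathbb F^\times$ with $\beta(\epsilon)=1$. Extend it trivially to $P$, and define $\nu$ and $e$ as in §4.

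The finite $\mathcal O$-algebra $\epsilon\Lambda_\bullet(A^{ab})$ is local. Its maximal ideal is the kernel of the map to $E$ induced by $\nu$. The same holds for its ring of invariants. Put
$$\mathcal R=\big(\epsilon\Lambda_\bullet(A^{ab})\big)^\Sigma\big/\,\mathrm{tr}_\Sigma\big(\epsilon\Lambda_\bullet(A^{ab})\big).$$
This ring is killed by $|\Sigma|$, so it is Artinian local. Let $\mathfrak m$ be its maximal ideal, which is again the kernel of $\nu$. Choose $\ell\ge1$ with $\mathfrak m^\ell=0$. Put
$$n=e\,[\mathcal G:A],\qquad N=n\ell+1.$$

Now choose $r$ so large that $(1+t)^{p^r}\equiv1$ modulo $(|\Sigma|,t^N)$. For $\Delta$ cyclic of order $p^r$, the assignment $\delta\mapsto1+t$ then defines a ring map $\mathcal R[\Delta]\to\mathcal R[t]/(t^N)$.

**Step 3: the congruence over the auxiliary extension.** Take $\psi$, $S'$ and $\tilde F$ from §4 for this $r$. Let $\tilde\xi=[\tilde X][1-g]^{-1}$, with $g\in\Gamma_0$, be a normalized characteristic element for $(\tilde F/K,S')$. Write $\tilde\zeta_U,\tilde\xi_U,\tilde u_U$ for the elements attached to $U\times\Delta$.

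The image of $\tilde\xi$ under $\Delta\to1$, divided by the Euler factors at $S'\setminus S$, is a normalized element for $(F/K,S)$. By Step 1 we may assume that it is $\xi$. Then $\tilde u_A$ maps to $u_A$ under $\Delta\to1$.

For $A<U\le B$ the transfer kills $1-z$, so $\mathrm{ver}(\tilde\zeta_U)=\mathrm{ver}(\tilde\xi_U)$. Subtract the congruences of Proposition 3.3 and Corollary 3.2(b) for the pair $A\times\Delta\trianglelefteq B\times\Delta$. We obtain
$$(\tilde u_A-1)\,\tilde\xi_A=\tilde\zeta_A-\tilde\xi_A\in\big(\mathrm{tr}_\Sigma\Lambda_\bullet(A^{ab})\big)[\Delta].$$
Let $y$ and $\eta$ be the images in $\mathcal R[t]/(t^N)$ of the invariant elements $\epsilon(\tilde u_A-1)$ and $\epsilon N_{A\times\Delta}(\tilde X)$. Then
$$\eta\,y=0.$$

**Step 4: cancellation.** Since $Z\subset A$, the group $\mathcal G$ acts on $\mathbb F[\mathcal G/A]$ through a $p$-group. So $\mathrm{Ind}_A^{\mathcal G}(\nu|_A)$ has a filtration with $[\mathcal G:A]$ graded pieces, all equal to $\nu$. By (1) and Corollary 4.2,
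$$(\nu\psi)\big(N_{A\times\Delta}\tilde X\big)=\big(\det(\nu\psi)(\tilde X)\big)^{[\mathcal G:A]}\in t^nE[\Delta]^\times.$$
Hence $\eta=t^n\omega-\alpha$, where $\omega$ is a unit and $\alpha$ has coefficients in $\mathfrak m$. From $t^n\omega y=\alpha y$ we get
$$t^{n\ell}\omega^\ell y=\alpha^\ell y=0 .$$
Since $N>n\ell$, the constant term of $y$ is zero. That constant term is the class of $\epsilon(u_A-1)$. This proves (11). ∎

Theorem B is proved.

## 7. Consequences

**Theorem 7.1.** *Let $F\supset K_\infty$ be a totally real $p$-adic Lie extension of $K$ of any dimension, unramified outside $S$. Let $g\in\mathcal G$ have nontrivial image in $\Gamma$. There is a presentation $(g,X)$ such that*
$$\det\rho(X)=\det(1-\rho(g))\,\mathcal L(\rho)\qquad\text{for every critical }\rho.$$

*Proof.* By base change we may assume $F\supset\mathbf Q(\mu_{p^\infty})^+$. Start with any presentation $(g,X)$. For each admissible subextension, consider the $x\in\Lambda(\mathcal G)^\times$ that satisfy the formula of Proposition 2.2(c) for all its critical representations. By Theorem B these sets are nonempty. They are closed and form a filtered family, so they have a common element $x$. Every critical representation factors through an admissible subextension. Multiply a row of $X$ by $x$. ∎

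**Proof of Theorem A.** Fix $p$ and take $F=L(\mu_{p^\infty})^+$. For $k=1$, Theorem B and Proposition 2.2(c) give $T\Omega^-_p(L/K)=0$.

Let $k\ge2$ and put $\mathfrak A=\mathbf Z_p[G]/(c-(-1)^k)$. In this eigenspace the motivic cohomology is torsion and the period is trivial. The $p$-part of the conjecture therefore says that $R\Gamma_c(\mathcal O_{K,S},\mathfrak A(1-k))$ has finite cohomology, and that its class in $K_0(\mathfrak A,\mathbf Q_p)$ is that of $(L_S(\chi,1-k))_\chi$.

The map $\Lambda\to\mathfrak A$, $\sigma\mapsto\kappa(\tilde\sigma)^k\tilde\sigma$, carries $\mathbb T$ to $\mathfrak A(1-k)$. So the assertion follows from Theorem 7.1, Lemma 2.1 and (2). The last term of (2) accounts exactly for the power of 2 in $\mathcal L$. ∎

**Proof of Theorem C.** Let $S,T$ be as in the introduction; $S$ need not contain the $p$-adic places. The Burns–Flach invariant can also be computed from the leading terms of $L_{S,T}$ and the $T$-modified Weil-étale complex ([BKS, §§2–3]; see [BS, §10] for general $G$).

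After tensoring with $\mathbf Z_p$, the compactly supported form of this complex is given by a square matrix $Y$ over $\mathbf Z_p[G]$ with cokernel $\mathrm{Sel}_S^T(L)\otimes\mathbf Z_p$. Moreover, $\det\chi(Y)=0$ exactly when $L_{S,T}(\chi,0)=0$. As in (4), there is a representative $u$ of $T\Omega_p^-$ with
$$L_{S,T}(\chi,0)=u(\chi)\det\chi(Y)\qquad(\chi\text{ odd}).$$

By Theorem A, $u$ is the reduced norm of a unit of $\mathbf Z_p[G]/(1+c)$. Lift this unit to $\mathbf Z_p[G]^\times$ and multiply a row of $Y$ by it. Then $\det\chi(Y)=L_{S,T}(\chi,0)$ for all odd $\chi$. For even $\chi$ both sides vanish; for the trivial character this uses $|S|\ge2$, which holds because $\mathbf Q$ has no CM extension unramified at all finite places. Thus $\mathrm{nr}(Y)=\theta^\#_{S,T}$.

Let $x\in\mathcal D(G)$. This ideal is stable under $\#$, so $x^\#Y^*$ is integral. Hence $x^\#\theta_{S,T}^\#$ lies in $\mathbf Z_p[G]$ and annihilates the cokernel of $Y$. Finally, $\mathrm{Sel}_S^T(L)$ surjects onto $\mathrm{Sel}^T_{S_\infty}(L)$, which contains $\mathrm{Cl}^T(L)^\vee$. So $x\theta_{S,T}$ annihilates $\mathrm{Cl}^T(L)\otimes\mathbf Z_p$ for every $p$. ∎
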